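\documentclass[11pt]{article}
\usepackage{amssymb, amsthm, amsmath}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{NN}[thm]{}
\newtheorem{df}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\dt}{\delta}
\newcommand{\ep}{\epsilon}
\newcommand{\CA}{$C^*$-algebra}
\newcommand{\SCA}{$C^*$-subalgebra}
\newcommand{\Au}{\overline{A}^{\,u}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\dist}{dist}

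\title{Simple AH-algebras without $\cZ$-stable Subalgebras\\ or Tracial Projections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $\cW$ be the Razak--Jacelon algebra. Nawata asked whether $\cW$ embeds into every simple \CA\ which is not of type I. We show that the answer is negative, even for nuclear \CA s with a unique tracial state. We construct a unital simple infinite dimensional AH-algebra $A$ with a unique tracial state such that every finitely generated \SCA\ of every $M_k(A)$ is residually finite dimensional. In particular, $A\otimes\cK$ has no non-zero $\cZ$-stable \SCA. We also show that no other simple non-elementary \CA\ can take the place of $\cW$ in the question.

Furthermore, using Carlsson's theorem on the Segal conjecture, we construct a unital simple infinite dimensional AH-algebra, with the same restriction on its subalgebras, whose uniform tracial completion has no projections other than $0$ and $1$.
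\end{abstract}

\section{Introduction}

Let $A$ be a simple \CA\ which is non-elementary, that is, not isomorphic to the compact operators on a Hilbert space. By a lemma which goes back to Glimm (\cite{Gl}), for every $k$ there is a non-zero homomorphism
$$
C_0((0,1])\otimes M_k\to A.
$$
One would like to know whether these maps can be assembled into a well-behaved simple subalgebra of $A$. Elliott and R\o rdam (\cite{ER}) showed that the Jiang--Su algebra $\cZ$ embeds unitally into $A$ when $A$ is unital and has real rank zero. Dadarlat, Hirshberg, Toms and Winter (\cite{DHTW}) found a unital simple AH-algebra into which $\cZ$ does not embed unitally. Later Robert and R\o rdam (\cite{RR}) found a sequence of unital simple non-elementary \CA s whose product has a character. Hence no \CA\ without characters maps unitally into all of them.

These results concern unital maps. They leave open the possibility that a classifiable \CA\ can always be found inside a small hereditary subalgebra. The natural candidate is the Razak--Jacelon algebra $\cW$ (\cite{Ja}), which is simple and $\cZ$-stable and has trivial $K$-theory. Nawata (Question 5.15(2) of \cite{Na}) asked whether every simple \CA\ which is not of type I receives a non-zero homomorphism from $\cW$.

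A related question concerns the uniform tracial completion $\Au$ of a unital \CA\ $A$ (see \cite{Oz}, \cite{CC} and \ref{Ncomp} below). If $A$ is simple, separable, nuclear and non-elementary, then every extreme tracial state of $A$ generates the hyperfinite $\mathrm{II}_1$ factor. So one expects $\Au$ to have many projections, even when $A$ is projectionless as in \cite{Bl} and \cite{JS}. Evington and Tikuisis (\cite{ET}) proved that $\Au$ has real rank zero if $A$ has uniform property $\Gamma$. Toms (\cite{To}) recently showed that uniform property $\Gamma$ can fail, by finding projections in a matrix algebra over $\Au$ which are not compared by traces (see also Mommaerts \cite{Mo} for $W^*$-bundles). This raises the more basic question of whether $\Au$ must contain any non-trivial projection.

We answer both questions in the negative. We first construct a unital simple non-elementary AH-algebra $A$ with a unique tracial state such that every finitely generated \SCA\ of $M_k(A)$ is residually finite dimensional, for every $k$. It follows that every homomorphism
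$$
C_0((0,1])\otimes\cZ\to A\otimes\cK
$$
is zero. Thus $A\otimes\cK$ contains neither $\cW$ nor any other classifiable \CA\ (\ref{Ccone} and \ref{Tmono}). The construction can also be arranged to avoid any prescribed simple non-elementary \CA\ (\ref{Cinit}). Elliott, Li and Niu (\cite{ELN}) recently found a simple AH-algebra which is not singly generated. In our example no simple non-elementary \SCA\ is even finitely generated.

We then construct a second AH-algebra $A$ with the same restriction on subalgebras and for which $\Au$ is projectionless (\ref{MT}). Each tracial state of $A$ admits a Haar unitary, by a theorem of Thiel (\cite{Th}). Nevertheless, the only self-adjoint elements of $A$ whose distribution does not depend on the tracial state are the scalars.

Several of the ideas that we use are known. Point evaluations give simplicity, as in Goodearl's construction (\cite{Go}). Euler classes force sections to vanish, as in Villadsen's second construction (\cite{Vi}), on which \cite{ELN} is also based. Our first example is of this type. For the second example we need to force an operator to be scalar on a block which carries almost all of the trace. For this we use irreducible representations of finite $p$-groups and Euler classes in stable cohomotopy. The use of the Segal conjecture to prove Borsuk--Ulam theorems for $p$-groups appears in the work of Bartsch (\cite{Ba}); we need a version for successive products. Finally, we place the primes $2$ and $3$ at the two ends of an arc, a device borrowed from the dimension drop algebras of Jiang and Su (\cite{JS}).

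\section{Notation}

\begin{NN}
Homomorphisms and subalgebras are not assumed to be unital. We write $T(A)$ for the tracial state space of a unital \CA\ $A$, $\tr$ for the normalized trace on a full matrix algebra, and $\cK$ for the compact operators on $\ell^2$. A \CA\ is \emph{residually finite dimensional} if its finite dimensional representations separate points.
\end{NN}

\begin{NN}\label{Ncomp}
Let $A$ be unital with $T(A)\neq\emptyset$, and put
$$
\|a\|_{2,u}=\sup_{\tau\in T(A)}\tau(a^*a)^{1/2}.
$$
The \emph{uniform tracial completion} $\Au$ is the \CA\ of norm bounded $\|\cdot\|_{2,u}$-Cauchy sequences in $A$, modulo the $\|\cdot\|_{2,u}$-null sequences. Each $\tau\in T(A)$ extends to $\Au$ by taking limits. These extensions separate the positive elements of $\Au$ from zero.

For a free ultrafilter $\omega$, the \emph{uniform tracial ultrapower} $A^\omega$ is $\ell^\infty(A)$ modulo the sequences with $\lim_\omega\|a_k\|_{2,u}=0$.
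\end{NN}

\begin{NN}\label{Nhom}
Let $V$ be a Hermitian vector bundle over a connected finite CW complex $X$, with fibers $V(x)$. Denote by $\Gamma(\End V)$ the \CA\ of continuous sections of $\End V$. It is a unital corner of a matrix algebra over $C(X)$, so an inductive limit of such algebras is an AH-algebra. Put $\ev_x(a)=a(x)$ and $\tr_x=\tr\circ\ev_x$. Every tracial state of $\Gamma(\End V)$ is an average of the $\tr_x$. A section which vanishes nowhere is a full element.
\end{NN}

\begin{NN}\label{Ntr}
Let $A$ be the closure of an increasing union of unital subalgebras $A_m=\Gamma(\End V_m)$ with base spaces $X_m$. Let $h\in A_n$ be self-adjoint, and suppose that $\tau(h)<\lambda$ for all $\tau\in T(A)$. Then, for all sufficiently large $m$,
$$
\tr_z(h)<\lambda\quad\text{for all }z\in X_m.
$$
Otherwise $\tr_{z_m}(h)\ge\lambda$ for infinitely many $m$ and some $z_m\in X_m$. A weak* cluster point of state extensions of the $\tr_{z_m}$ would then be a tracial state $\tau$ with $\tau(h)\ge\lambda$.
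\end{NN}

\begin{NN}
Let $G$ be a finite group. Representations of $G$ are finite dimensional. If $W$ is an orthogonal representation, then $W^G$ is its fixed subspace and $S^W$ is its one-point compactification, based at $\infty$. If $L$ is a $G$-space, then $L_+$ is $L$ with a disjoint base point. We do not distinguish a based space from its suspension spectrum. We write $\Map$ for function spectra and $Q^{hG}$ for homotopy fixed points. For a prime $p$, let $\Sp/p$ be the mod $p$ Moore spectrum. Its homotopy groups are finite $p$-groups, and the bottom cell $S^0\to\Sp/p$ generates $\pi_0(\Sp/p)=\Z/p$. Spectra occur only in Section 3.
\end{NN}

\section{Zeros of equivariant maps}

We will use the Segal conjecture in the following form. It is equivalent, by Spanier--Whitehead duality, to the statement for the $RO(P)$-graded stable cohomotopy of finite $P$-complexes.

\begin{thm}[Carlsson \cite{Ca}; see also \cite{AHJM}]\label{Segal}
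Let $P$ be a finite group, let $I$ be the augmentation ideal of its Burnside ring, and let $Q$ be a finite genuine $P$-spectrum. Then the natural map $\pi_0^P(Q)\to\pi_0(Q^{hP})$ induces an isomorphism
$$
\varprojlim_k\ \pi_0^P(Q)/I^k\pi_0^P(Q)\cong\pi_0(Q^{hP}).
$$
\end{thm}

\begin{df}\label{Dess}
Let $p$ be a prime, $G$ a finite group, $L$ a finite free $G$-CW complex and $W$ an orthogonal representation of $G$. Put
$$
E(G,L,W)=\Map(L_+,S^W\wedge\Sp/p)^{hG}.
$$
Let $e(G,L,W)\in\pi_0E(G,L,W)$ be the class of the composition
$$
L_+\to S^0\to S^W\to S^W\wedge\Sp/p.
$$
Here the first two maps send $L$ to $0\in W$, and the last is given by the bottom cell. We say that $(G,L,W)$ is \emph{$p$-essential} if $e(G,L,W)\neq0$. For example, the triple consisting of the trivial group, a point and the zero representation is $p$-essential.

Each free cell of $L$ contributes a shift of $\Sp/p$ to $E(G,L,W)$. Therefore $E(G,L,W)$ is a finite spectrum whose homotopy groups are finite $p$-groups.
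\end{df}

\begin{lem}\label{Lext}
Let $(G,L,W)$ be $p$-essential. Let $P$ be a finite $p$-group and let $U$ be an orthogonal representation of $P$ with $U^P=0$. Then there is a connected finite free $P$-CW complex $L'$ such that
$$
(G\times P,\ L\times L',\ W\oplus U)
$$
is $p$-essential.
\end{lem}

\begin{proof}
Write $E=E(G,L,W)$ and $e=e(G,L,W)$. Give $E$ the trivial action of $P$ and form the finite genuine $P$-spectrum $Q=E\wedge S^U$. Let $\xi\in\pi_0^P(Q)$ be the smash product of $e$ with the inclusion $S^0\to S^U$. Since $U^P=0$, passing to geometric fixed points gives a homomorphism
$$
\Phi:\pi_0^P(Q)\to\pi_0(E)\quad\text{with}\quad\Phi(\xi)=e.
$$
For a finite $P$-set $\Lambda$ and $\zeta\in\pi_0^P(Q)$ one has $\Phi([\Lambda]\zeta)=|\Lambda^P|\,\Phi(\zeta)$. Moreover $|\Lambda^P|\equiv|\Lambda|\pmod p$. It follows that
$$
\Phi(I^k\pi_0^P(Q))\subset p^k\pi_0(E),
$$
and the right side is zero for large $k$. Since $e\ne0$, Theorem \ref{Segal} shows that the image of $\xi$ in $\pi_0(Q^{hP})$ is not zero.

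Choose a contractible free $P$-CW complex whose skeleta $L_k$ are finite. Then $Q^{hP}$ is the homotopy limit of the spectra $\Map((L_k)_+,Q)^{hP}$. Their homotopy groups are finite, so the $\varprojlim^1$ term in the Milnor sequence vanishes. Hence the image of $\xi$ in $\pi_0\Map((L_k)_+,Q)^{hP}$ is non-zero for some $k\ge1$. Put $L'=L_k$, which is connected.

Smashing with the sphere $S^U$ commutes with homotopy limits. Taking homotopy fixed points first for $G$ and then for $P$, we obtain
$$
E(G\times P,L\times L',W\oplus U)\simeq\Map(L'_+,E\wedge S^U)^{hP}.
$$
This equivalence takes $e(G\times P,L\times L',W\oplus U)$ to the image of $\xi$.
\end{proof}

\begin{lem}\label{Lzero}
Let $(G,L,W)$ be $p$-essential. Let
$$
(h,s):[0,1]\times L\to\R\oplus W
$$
be continuous and equivariant, where $G$ acts trivially on $[0,1]$ and on $\R$. Suppose that $h(0,\ell)\le0\le h(1,\ell)$ for all $\ell\in L$. Then $(h,s)$ has a zero.
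\end{lem}

\begin{proof}
Suppose that it has none. Extend $(h,s)$ to $\Psi:\R\times L\to\R\oplus W$ by
$$
\Psi(t,\ell)=\begin{cases}(h(0,\ell)+t,\ s(0,\ell))&\text{if }t\le0,\\
(h(1,\ell)+t-1,\ s(1,\ell))&\text{if }t\ge1.\end{cases}
$$
Then $\Psi$ is equivariant and has no zero. It is at bounded distance from $\Psi_0(t,\ell)=(t,0)$, so the linear homotopy between $\Psi$ and $\Psi_0$ is proper. Thus they induce equivariantly homotopic based maps
$$
S^1\wedge L_+\to S^{\R\oplus W}.
$$
The map induced by $\Psi$ takes values in $S^{\R\oplus W}\setminus\{0\}$, which contracts equivariantly to $\infty$. The map induced by $\Psi_0$ is the suspension of the map $L_+\to S^W$ in \ref{Dess}. So $e(G,L,W)=0$, a contradiction.
\end{proof}

\section{Branched AH-algebras}

\begin{df}\label{Dbr}
Let $V$ be a Hermitian bundle of rank $N$ over a connected finite CW complex $X$, and let $B=\Gamma(\End V)$. A \emph{$p$-branch} over $B$ consists of
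\begin{enumerate}
\item a finite $p$-group $P$ and two inequivalent irreducible unitary representations $H$ and $K$ of $P$;
\item a representation $\rho:B\to\End(R)$ which is a direct sum of $j\ge1$ point evaluations, with repetitions allowed;
\item a connected finite free $P$-CW complex $L$.
\end{enumerate}
Its \emph{multiplicity} and its \emph{weight} are
$$
\kappa=\dim H+j\dim K\quad\text{and}\quad w=\frac{\dim H}{\kappa}.
$$

Let $F$ be the bundle over $X$ with fibers
$$
F(x)=(V(x)\otimes H)\oplus(R\otimes K).
$$
The group $P$ acts on each fiber through $H$ and $K$. Put $Y=L/P$. Then $V'=(F\times L)/P$ is a Hermitian bundle of rank $\kappa N$ over $X\times Y$. For $a\in B$, the operator
\begin{equation}\label{ephi}
(a(x)\otimes1_H)\oplus(\rho(a)\otimes1_K)
\end{equation}
commutes with $P$. So (\ref{ephi}) defines a unital monomorphism $B\to\Gamma(\End V')$.
\end{df}

\begin{NN}\label{Ntheta}
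Keep the notation of \ref{Dbr}, and let $z=(x,y)\in X\times Y$. A point $\ell\in L$ over $y$ identifies $V'(z)$ with $F(x)$. An operator $b\in\End V'(z)$ then becomes an operator $b^\ell$ on $F(x)$, and $b^{g\ell}=gb^\ell g^{-1}$ for $g\in P$.

Let $D(z)\subset\End V'(z)$ be the \SCA\ of those $b$ for which $b^\ell$ commutes with $P$. By Schur's lemma,
\begin{equation}\label{eD}
D(z)=(\End V(x)\otimes1_H)\oplus(\End(R)\otimes1_K).
\end{equation}
Let $q$ be the projection of $F(x)$ onto $V(x)\otimes H$, and define
$$
\theta_z:\End V'(z)\to\End V(x),\qquad\theta_z(b)=(\mathrm{id}\otimes\tr)(qb^\ell q).
$$
This does not depend on $\ell$. The maps $\theta_z$ are unital and completely positive, and they depend continuously on $z$. The restriction of $\theta_z$ to $D(z)$ is a homomorphism, and $\theta_z$ sends (\ref{ephi}) to $a(x)$. Moreover,
\begin{equation}\label{ew}
\tr(b)\ge w\,\tr(\theta_z(b))\quad\text{for all }b\ge0.
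\end{equation}
\end{NN}

\begin{NN}\label{Nsigma}
Membership in $D(z)$ can be expressed by an equivariant equation. Choose an integer $r$ and a continuous map $\iota:\End F\to\C^r$ which is linear and injective on each fiber. Let
$$
U=\Big\{u:P\to\C^r:\ \sum_{g\in P}u(g)=0\Big\}.
$$
We regard $U$ as a real representation, with $P$ acting by left translation. Then $U^P=0$. For $b\in\End V'(z)$ and $\ell$ over $y$, define $\sigma(b,\ell)\in U$ by
$$
\sigma(b,\ell)(g)=\iota\Big(g^{-1}b^\ell g-\frac1{|P|}\sum_{g'\in P}(g')^{-1}b^\ell g'\Big).
$$
Then $\sigma$ is continuous, $\sigma(b,g\ell)=g\,\sigma(b,\ell)$, and
\begin{equation}\label{esig}
\sigma(b,\ell)=0\quad\text{if and only if}\quad b\in D(z).
\end{equation}
It is important that $U$ is chosen from $V$ and the data (1) and (2) of \ref{Dbr} alone. It does not depend on $L$.
\end{NN}

\begin{df}\label{Dcon}
Let $\Pi=\{2\}$ or $\Pi=\{2,3\}$. We construct Hermitian bundles $V_n$ of rank $N_n$ over connected finite CW complexes $X_n$, together with unital inclusions $A_n\subset A_{n+1}$ of the algebras $A_n=\Gamma(\End V_n)$. Let $X_0$ be a point and $A_0=\C$. As soon as $A_k$ is constructed, fix a dense sequence $(b_{k,l})_{l\ge0}$ in it.

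Suppose that $A_0,\dots,A_n$ have been constructed. The next stage is obtained in four steps.

(1) Choose a non-empty finite set $Z_n\subset X_n$ such that, for all $k,l\le n$, the section $b_{k,l}\in A_n$ attains its norm on $Z_n$.

(2) Choose an integer $d_n\ge n+1$, with $d_n\ge d_{n-1}$ if $n\ge1$. For each $p\in\Pi$ choose $P_{n,p}$, $H_{n,p}$ and $K_{n,p}$ as in \ref{Dbr}(1), and an integer $j_{n,p}\ge|Z_n|$, such that
$$
\kappa_n=\dim H_{n,p}+j_{n,p}\dim K_{n,p}
$$
does not depend on $p$. These are the free parameters of the construction. Let $\rho_{n,p}$ be a sum of $j_{n,p}$ point evaluations which contains $\bigoplus_{z\in Z_n}\ev_z$. Let $U_{n,p}$ be given by \ref{Nsigma}.

(3) For each $p\in\Pi$, use \ref{Lext} and induction on $n$ to choose a connected finite free $P_{n,p}$-CW complex $L_{n,p}$ such that
\begin{equation}\label{eess}
\Big(\prod_{i=0}^nP_{i,p},\ \prod_{i=0}^nL_{i,p},\ \bigoplus_{i=0}^nU_{i,p}^{\oplus d_i}\Big)\quad\text{is $p$-essential.}
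\end{equation}
We now have a $p$-branch over $A_n$. Denote its weight by $w_{n,p}$, and put $Y_{n,p}=L_{n,p}/P_{n,p}$.

(4) Put $N_{n+1}=\kappa_nN_n$. If $\Pi=\{2\}$, let $X_{n+1}=X_n\times Y_{n,2}$, and use the bundle and the monomorphism of \ref{Dbr}.

If $\Pi=\{2,3\}$, let $X_{n+1}$ be obtained from the disjoint union of $X_n\times Y_{n,2}$ and $X_n\times Y_{n,3}$ by attaching an arc from a vertex of the first to a vertex of the second. Over the two products use \ref{Dbr}. At each end of the arc, (\ref{ephi}) is unitarily equivalent to the sum of $\bigoplus_{z\in Z_n}\ev_z$ and $\kappa_n-|Z_n|$ further point evaluations. Join the further points at one end to those at the other by paths in $X_n$, and trivialize $V_n$ along these paths. This gives a continuous path of unital representations of $A_n$ on $\C^{N_{n+1}}$. Each of them contains $\bigoplus_{z\in Z_n}\ev_z$, and the two end points are unitarily equivalent to the given representations. Use these unitary equivalences to attach the trivial bundle over the arc. This defines $V_{n+1}$ and the inclusion $A_n\subset A_{n+1}$.

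We call the inductive limit $A=\overline{\bigcup_nA_n}$ a \emph{branched AH-algebra}.
\end{df}

\begin{lem}\label{Lsimple}
A branched AH-algebra is unital, separable, simple and non-elementary.
\end{lem}

\begin{proof}
Let $a\in A_k$ be non-zero. Choose $l$ with $\|a-b_{k,l}\|<\|a\|/2$, and let $n\ge k,l$. Since $\|b_{k,l}\|>\|a\|/2$, step (1) gives $z\in Z_n$ with $a(z)\ne0$. Every point evaluation of $A_{n+1}$, restricted to $A_n$, contains $\ev_z$. So $a$ vanishes nowhere on $X_{n+1}$ and is full. Every non-zero closed ideal of $A$ meets some $A_k$ non-trivially, so $A$ is simple. Since $\kappa_n\ge2$, we have $N_n\to\infty$. Thus the unital algebra $A$ is infinite dimensional, and hence non-elementary.
\end{proof}

\begin{NN}\label{NTheta}
Let $A$ be a branched AH-algebra, let $p\in\Pi$ and let $n<m$. Put
$$
Y^p_{n,m}=Y_{n,p}\times\cdots\times Y_{m-1,p}.
$$
By step (4), $X_n\times Y^p_{n,m}$ is a subspace of $X_m$. For a point $z=(x,y_n,\dots,y_{m-1})$ of this subspace, put $z_i=(x,y_n,\dots,y_{i-1})\in X_i$. In particular $z_n=x$ and $z_m=z$. Define unital completely positive maps $\Theta_i^z:A_m\to\End V_i(z_i)$ by
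$$
\Theta_m^z=\ev_z\quad\text{and}\quad\Theta_i^z=\theta_{z_{i+1}}\circ\Theta_{i+1}^z\qquad(n\le i<m).
$$
By \ref{Ntheta},
\begin{equation}\label{eres}
\Theta_n^z(a)=a(x)\quad\text{for all }a\in A_n.
\end{equation}
\end{NN}

\begin{lem}\label{Lmain}
Let $A$ be a branched AH-algebra, let $p\in\Pi$ and $n<m$, and let $a_1,\dots,a_d\in A_m$ with $d\le d_n$. Let $x:[0,1]\to X_n$ be a path and let $h:X_m\to\R$ be a continuous function such that
$$
h(x(0),y)\le0\le h(x(1),y)\quad\text{for all }y\in Y^p_{n,m}.
$$
Then there are $t\in[0,1]$ and $y\in Y^p_{n,m}$ such that $z=(x(t),y)$ satisfies the following:
\begin{enumerate}
\item $h(z)=0$;
\item $\Theta^z_{i+1}(a_k)\in D(z_{i+1})$ for $n\le i<m$ and $1\le k\le d$;
\item $\Theta_i^z$ is a homomorphism on $C^*(1,a_1,\dots,a_d)$ for $n\le i\le m$.
\end{enumerate}
In particular, for every $x\in X_n$ there is $z\in\{x\}\times Y^p_{n,m}$ satisfying (2) and (3).
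\end{lem}

\begin{proof}
For $t\in[0,1]$ and $\ell=(\ell_0,\dots,\ell_{m-1})\in\prod_{i<m}L_{i,p}$, put
$$
z(t,\ell)=(x(t),[\ell_n],\dots,[\ell_{m-1}]).
$$
For $n\le i<m$, define
$$
s_i(t,\ell)=\Big(\sigma\big(\Theta_{i+1}^{z(t,\ell)}(a_k),\ell_i\big)\Big)_{k=1}^d\in U_{i,p}^{\oplus d}\subset U_{i,p}^{\oplus d_i}.
$$
Here we use $d\le d_n\le d_i$. For $i<n$ put $s_i=0$. The point $z(t,\ell)$ is invariant under $\prod_{i<m}P_{i,p}$. So, by \ref{Nsigma}, $s=(s_0,\dots,s_{m-1})$ is continuous and equivariant. By (\ref{eess}) and \ref{Lzero}, the map $(t,\ell)\mapsto(h(z(t,\ell)),s(t,\ell))$ has a zero. In view of (\ref{esig}), this gives (1) and (2).

Statement (3) holds for $i=m$. Suppose that it holds for $i+1$. Then, by (2), $\Theta^z_{i+1}$ maps $C^*(1,a_1,\dots,a_d)$ into $D(z_{i+1})$, on which $\theta_{z_{i+1}}$ is a homomorphism. So (3) holds for $i$.

For the last assertion, take a constant path and $h=0$.
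\end{proof}

\section{Finitely generated subalgebras}

\begin{lem}\label{Lucp}
Let $A$ be a branched AH-algebra, let $x\in X_n$, and let $c_1,\dots,c_d\in A$ with $d\le d_n$. Then $\ev_x:A_n\to\End V_n(x)$ extends to a unital completely positive map $\Theta:A\to\End V_n(x)$ which is a homomorphism on $C^*(1,c_1,\dots,c_d)$.
\end{lem}

\begin{proof}
For $m>n$ choose $a_{1,m},\dots,a_{d,m}\in A_m$ with $\lim_ma_{k,m}=c_k$. By \ref{Lmain} and (\ref{eres}), there are unital completely positive maps $\Psi_m:A_m\to\End V_n(x)$ which extend $\ev_x$ and are homomorphisms on $C^*(1,a_{1,m},\dots,a_{d,m})$.

Fix a free ultrafilter $\omega$. Since the range is finite dimensional, $\Theta(a)=\lim_\omega\Psi_m(a)$ exists for every $a\in\bigcup_mA_m$. It extends by continuity to a unital completely positive map on $A$. Because the $\Psi_m$ are contractive, $\lim_\omega\Psi_m(b_m)=\Theta(b)$ whenever $b_m\in A_m$ and $b_m\to b$. Hence, for every non-commutative $*$-polynomial $v$,
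\begin{align*}
\Theta(v(c_1,\dots,c_d))&=\lim_\omega v(\Psi_m(a_{1,m}),\dots,\Psi_m(a_{d,m}))\\
&=v(\Theta(c_1),\dots,\Theta(c_d)).\qedhere
\end{align*}
\end{proof}

\begin{thm}\label{Trfd}
Let $A$ be a branched AH-algebra and let $k\ge1$. Then every finitely generated \SCA\ of $M_k(A)$ is residually finite dimensional.
\end{thm}

\begin{proof}
Such a subalgebra is contained in $M_k(C)$, where $C=C^*(1,c_1,\dots,c_d)$ and $c_1,\dots,c_d\in A$ are the entries of its generators. Let $c\in M_k(C)$ have norm one. Choose $n\ge d$ and $b\in M_k(A_n)$ with $\|b-c\|<1/4$. Choose $x\in X_n$ with $\|b(x)\|=\|b\|$, and let $\Theta$ be given by \ref{Lucp}. Then $\mathrm{id}_{M_k}\otimes\Theta$ restricts to a representation $\pi$ of $M_k(C)$ of dimension $kN_n$, and
\begin{equation}\label{ehalf}
\|\pi(c)\|\ge\|b(x)\|-\|b-c\|>1/2.
\end{equation}
\end{proof}

The next lemma is standard.

\begin{lem}\label{Lher}
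Let $A$ be a unital \CA, let $b\in(A\otimes\cK)_+$ and let $\ep>0$. Then the hereditary \SCA\ generated by $(b-\ep)_+$ embeds into $M_k(A)$ for some $k$.
\end{lem}

\begin{proof}
Choose $k$ and $b'\in M_k(A)_+$ with $\|b-b'\|<\ep$. By Lemma 2.2 of \cite{KR}, there is $r\in A\otimes\cK$ with $(b-\ep)_+=rb'r^*$. Put $v=r(b')^{1/2}$. Then $vv^*=(b-\ep)_+$ and $v^*v\in M_k(A)$. The polar decomposition of $v$ gives an isomorphism between the hereditary \SCA s generated by $vv^*$ and by $v^*v$.
\end{proof}

\begin{cor}\label{Ccone}
Let $A$ be a branched AH-algebra.
\begin{enumerate}
\item If $D$ is a unital finitely generated \CA\ with no non-zero finite dimensional representation, then every homomorphism $C_0((0,1])\otimes D\to A\otimes\cK$ is zero.
\item $A\otimes\cK$ has no non-zero $\cZ$-stable \SCA. In particular, every homomorphism $\cW\to A\otimes\cK$ is zero.
\item $A\otimes\cK$ has no simple non-elementary \SCA\ of real rank zero.
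\item No simple non-elementary \SCA\ of $M_k(A)$ is finitely generated.
\end{enumerate}
\end{cor}

\begin{proof}
(1) Suppose that $\psi$ is a non-zero homomorphism. Let $g\in C_0((0,1])$ be the identity function and put $b=\psi(g\otimes1)$. Since $g\otimes1$ is strictly positive, $b\ne0$. Let $0<\ep<\|b\|$ and put $J=C_0((\ep,1])\otimes D$. Then $J$ is generated by $(g-\ep)_+\otimes1$ and the elements $(g-\ep)_+\otimes v$, where $v$ runs through a finite generating set of $D$. Also $\psi(J)$ is non-zero and lies in the hereditary \SCA\ generated by $(b-\ep)_+$. By \ref{Lher} and \ref{Trfd}, $J$ has a finite dimensional irreducible representation. Every irreducible representation of $J$ is a point evaluation followed by an irreducible representation of $D$. This is a contradiction.

(2) The algebra $\cZ$ is unital, simple and infinite dimensional, and it is singly generated by \cite{TW}. So (1) applies to it. If $c$ is a non-zero positive contraction in a \CA\ $C$, then $f\otimes v\mapsto f(c)\otimes v$ defines a non-zero homomorphism $C_0((0,1])\otimes\cZ\to C\otimes\cZ$. Thus $C\otimes\cZ$ does not embed into $A\otimes\cK$. The algebra $\cW$ is simple and $\cZ$-stable (\cite{Ja}).

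(3) Such a subalgebra has a unital corner of real rank zero without finite dimensional representations. By \cite{ER}, this corner contains $\cZ$, contrary to (2).

(4) A simple non-elementary \CA\ has no non-zero finite dimensional representation. Now apply \ref{Trfd}.
\end{proof}

\begin{thm}\label{Tmono}
There is a branched AH-algebra $A$ with a unique tracial state. Moreover, if $C$ is any separable \CA\ which is not residually finite dimensional, then $A$ can be chosen so that $C$ does not embed into $M_k(A)$ for any $k$.
\end{thm}

\begin{proof}
In \ref{Dcon} take $\Pi=\{2\}$ and $P_{n,2}=\Z/2$. Let $H_{n,2}$ be the non-trivial character, let $K_{n,2}$ be the trivial character, and let $j_{n,2}=|Z_n|$. Then $w_{n,2}\le1/2$. For self-adjoint $a\in A_n$ and $(x,y)\in X_{n+1}$,
$$
\tr_{(x,y)}(a)=w_{n,2}\tr_x(a)+(1-w_{n,2})\tr(\rho_{n,2}(a)).
$$
So the oscillation of $z\mapsto\tr_z(a)$ on $X_m$ tends to zero as $m\to\infty$. By \ref{Nhom}, all tracial states of $A$ agree on $a$. Since $T(A)\ne\emptyset$, the algebra $A$ has a unique tracial state. This holds for every choice of the $d_n$.

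Now let $C$ be given. Choose $c_1\in C$ of norm one which is annihilated by all finite dimensional representations of $C$. Extend it to a generating sequence $c_1,c_2,\dots$, and put $C_d=C^*(c_1,\dots,c_d)$. We claim that for every $N\ge1$ there is an integer $d(N)$ such that
\begin{equation}\label{edN}
\|\pi(c_1)\|\le1/2\quad\text{for every homomorphism }\pi:C_{d(N)}\to M_N.
\end{equation}
Otherwise there are homomorphisms $\pi_d:C_d\to M_N$ with $\|\pi_d(c_1)\|>1/2$ for all $d$. Their limit along a free ultrafilter extends to a homomorphism $C\to M_N$ which does not annihilate $c_1$. This proves the claim.

The rank $N_n$ is known when $d_n$ is chosen. So we may require $d_n\ge n^2d(nN_n)$ for $n\ge1$. Suppose that $C\subset M_k(A)$. Choose $n\ge k$ and $b\in M_k(A_n)$ with $\|b-c_1\|<1/4$. The matrices $c_1,\dots,c_{d(nN_n)}$ have at most $d_n$ entries altogether. Apply \ref{Lucp} to these entries, at a point where $b$ attains its norm. As in (\ref{ehalf}), we obtain a representation $\pi$ of $C_{d(nN_n)}$ of dimension $kN_n\le nN_n$ with $\|\pi(c_1)\|>1/2$. This contradicts (\ref{edN}).
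\end{proof}

\begin{cor}\label{Cinit}
For every simple non-elementary \CA\ $C$ there is a unital simple non-elementary AH-algebra $A$ with a unique tracial state such that every homomorphism $C\to A\otimes\cK$ is zero.
\end{cor}

\begin{proof}
A non-zero homomorphism on $C$ is injective, so we may assume that $C$ is separable. Let $c\in C_+$ have norm one, and let $C'$ be the hereditary \SCA\ of $C$ generated by $(c-1/2)_+$. It is simple and non-elementary. Apply \ref{Tmono} to $C'$. By \ref{Lher}, an embedding of $C$ into $A\otimes\cK$ would give an embedding of $C'$ into some $M_k(A)$.
\end{proof}

\begin{rem}
Theorem \ref{Segal} is not needed for the algebras of \ref{Tmono}. There $U_{n,2}^{\oplus d_n}$ is a sum of, say, $r_n$ copies of the real sign representation. One may take $L_{n,2}=S^{r_n}$ with the antipodal action. Then (\ref{eess}) is detected by the top Stiefel--Whitney class on a product of real projective spaces. In the next section we use \ref{Lext} for non-abelian groups.
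\end{rem}

\section{Projections in the tracial completion}

\begin{lem}\label{Lnum}
Let $N$ and $J$ be positive integers and let $0<\ep<1$. Then there are positive integers $\alpha\ge\beta$, $\gamma$, $j_2\ge J$, $j_3\ge J$ and $\kappa$ such that
$$
\kappa=2^\alpha+j_22^\beta=3^\gamma+j_3,\qquad 2^\beta>Nj_3,\qquad j_22^\beta<\ep\kappa\quad\text{and}\quad j_3<\ep\kappa.
$$
\end{lem}

\begin{proof}
Choose $j_3\ge J$ with $j_3\equiv7\pmod8$. Then choose $\beta\ge3$ with $2^\beta>Nj_3$. The residues modulo $2^\beta$ which are congruent to $1$ modulo $8$ form a cyclic group generated by $9$. So the set of $\gamma$ for which $2^\beta$ divides $3^\gamma+j_3$ contains an infinite arithmetic progression. Since $\log_23$ is irrational, there are arbitrarily large $\gamma$ in this progression for which some integer $\alpha$ satisfies
$$
1+\ep/4<3^\gamma/2^\alpha<1+\ep/2.
$$
Take $\gamma$ so large that $\alpha\ge\beta$, $j_3<(\ep/2)2^\alpha$ and $(\ep/4)2^\alpha\ge J2^\beta$. Put $\kappa=3^\gamma+j_3$. Then $\kappa-2^\alpha$ is divisible by $2^\beta$ and lies strictly between $(\ep/4)2^\alpha$ and $\ep2^\alpha$. Put $j_2=(\kappa-2^\alpha)/2^\beta$.
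\end{proof}

\begin{NN}\label{Npar}
The group generated by the cyclic shift on $\C^p$ and the matrix $\mathrm{diag}(1,\zeta,\dots,\zeta^{p-1})$, where $\zeta=e^{2\pi i/p}$, has order $p^3$ and acts irreducibly. Denote it by $G_p$. For $r\ge1$, the group $G_p^r$ acts irreducibly on $(\C^p)^{\otimes r}$.

We now fix the parameters in \ref{Dcon}. Take $\Pi=\{2,3\}$ and $d_n=n+1$. At stage $n$ apply \ref{Lnum} with $N=N_n$, $J=|Z_n|$ and $\ep=1/(8N_n)$. This gives $\alpha_n$, $\beta_n$, $\gamma_n$, $j_{n,2}$, $j_{n,3}$ and $\kappa_n$. Put
\begin{align*}
P_{n,2}&=G_2^{\alpha_n}\times G_2^{\beta_n},&H_{n,2}&=(\C^2)^{\otimes\alpha_n},&K_{n,2}&=(\C^2)^{\otimes\beta_n},\\
P_{n,3}&=G_3^{\gamma_n},&H_{n,3}&=(\C^3)^{\otimes\gamma_n},&K_{n,3}&=\C.
\end{align*}
Here $P_{n,2}$ acts on $H_{n,2}$ through its first factor and on $K_{n,2}$ through its second factor, and $K_{n,3}$ is the trivial representation. Both branches have multiplicity $\kappa_n$. For the rest of this section, $A$ is the resulting branched AH-algebra.

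Put $\dt_{n,p}=\sum_{i\ge n}(1-w_{i,p})$. Since $1-w_{i,p}<1/(8N_i)$ and $N_{i+1}\ge2N_i$,
\begin{equation}\label{edt}
\dt_{n,p}\le\frac1{4N_n}\qquad(p=2,3).
\end{equation}
We also have
\begin{equation}\label{ear}
\dt_{n,3}=\frac{j_{n,3}}{\kappa_n}+\dt_{n+1,3},\qquad 2^{\beta_n}\mid\kappa_n\quad\text{and}\quad2^{\beta_n}\ge N_nj_{n,3}+1.
\end{equation}
\end{NN}

\begin{lem}\label{Lrank}
Let $p\in\{2,3\}$, let $n<m$, let $z\in X_n\times Y^p_{n,m}$ and let $n\le i\le m$. Let $a\in A_m$ be a positive contraction. Then
\begin{equation}\label{etr}
|\tr_z(a)-\tr(\Theta_i^z(a))|\le\dt_{i,p}.
\end{equation}
Suppose in addition that $\Theta_i^z$ is a homomorphism on $C^*(1,a)$ and that $\tr_z(a-a^2)<\eta$. Then the spectral projection $e$ of $\Theta_i^z(a)$ for $[1/2,1]$ satisfies
\begin{equation}\label{erk}
\Big|\tr_z(a)-\frac{\rank e}{N_i}\Big|\le\dt_{i,p}+4\eta.
\end{equation}
\end{lem}

\begin{proof}
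We have $\prod_{k=i}^{m-1}w_{k,p}\ge1-\dt_{i,p}$. So, by (\ref{ew}),
\begin{equation}\label{elow}
\tr_z(b)\ge(1-\dt_{i,p})\tr(\Theta_i^z(b))\quad\text{for all }b\in(A_m)_+.
\end{equation}
Applying this to $a$ and to $1-a$ gives (\ref{etr}).

Now put $a'=\Theta_i^z(a)$. Under the additional assumptions, (\ref{elow}) applied to $a-a^2$ gives $\tr(a'-(a')^2)\le2\eta$, because $\dt_{i,p}\le1/4$. Since $\min\{\lambda,1-\lambda\}\le2\lambda(1-\lambda)$ on $[0,1]$, it follows that $|\tr(a')-\tr(e)|\le4\eta$. Together with (\ref{etr}), this gives (\ref{erk}).
\end{proof}

\begin{thm}\label{Tproj}
Let $A$ be as in \ref{Npar} and let $f:T(A)\to\R$ be a function. Suppose that for every $\eta>0$ there is a positive contraction $a\in A$ such that
\begin{equation}\label{ehyp}
|\tau(a)-f(\tau)|<\eta\quad\text{and}\quad\tau(a-a^2)<\eta\quad\text{for all }\tau\in T(A).
\end{equation}
Then $f$ is identically $0$ or identically $1$.
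\end{thm}

\begin{proof}
The function $f$ is continuous and takes values in $[0,1]$. By density, the element $a$ in (\ref{ehyp}) can be taken in $\bigcup_nA_n$.

\emph{Step 1: $f$ is constant.} Let $f_-$ and $f_+$ be its minimum and maximum, and suppose that $\ep=(f_+-f_-)/10>0$. Choose $n$ with $1/N_n<\ep$ for which there is a positive contraction $b\in A_n$ with $|\tau(b)-f(\tau)|<\ep/2$ for all $\tau\in T(A)$. The interval $[f_-+3\ep,f_+-3\ep]$ has length $4\ep$. So it contains a number $c$ with
\begin{equation}\label{ec}
\dist(c,N_n^{-1}\Z)=\frac1{2N_n}.
\end{equation}
By \ref{Nhom}, and since $X_n$ is path connected, there is a path $x:[0,1]\to X_n$ with
$$
\tr_{x(0)}(b)<f_-+\ep\quad\text{and}\quad\tr_{x(1)}(b)>f_+-\ep.
$$

Let $0<\eta<1/(16N_n)$, so that $\eta<\ep/2$. By (\ref{ehyp}) and \ref{Ntr}, there are $m>n$ and a positive contraction $a\in A_m$ such that
$$
|\tr_z(a-b)|<\ep\quad\text{and}\quad\tr_z(a-a^2)<\eta\quad\text{for all }z\in X_m.
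$$
Let $y\in Y^3_{n,m}$ and $t\in[0,1]$. By (\ref{etr}), (\ref{eres}) and (\ref{edt}),
$$
|\tr_{(x(t),y)}(b)-\tr_{x(t)}(b)|\le\dt_{n,3}<\ep.
$$
Therefore
$$
\tr_{(x(0),y)}(a)<f_-+3\ep\le c\le f_+-3\ep<\tr_{(x(1),y)}(a).
$$
Apply \ref{Lmain} with $p=3$, the single element $a$ and $h(z)=\tr_z(a)-c$. We obtain a point $z$ with $\tr_z(a)=c$ such that $\Theta_n^z$ is a homomorphism on $C^*(1,a)$. By (\ref{erk}) and (\ref{edt}),
$$
\dist(c,N_n^{-1}\Z)\le\frac1{4N_n}+4\eta<\frac1{2N_n}.
$$
This contradicts (\ref{ec}). So $f$ is constant. From now on $c$ denotes its value.

\emph{Step 2: rational approximations of $c$.} Fix $n\ge0$ and $\eta>0$. By (\ref{ehyp}) and \ref{Ntr}, there are $m>n$ and a positive contraction $a\in A_m$ such that
$$
|\tr_z(a)-c|<\eta\quad\text{and}\quad\tr_z(a-a^2)<\eta\quad\text{for all }z\in X_m.
$$
Apply the last assertion of \ref{Lmain} to $a$ with $p=3$. Then (\ref{erk}), with $i=n$, gives
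$$
\dist(c,N_n^{-1}\Z)\le\dt_{n,3}+5\eta.
$$
Apply it again with $p=2$. We obtain $z\in X_n\times Y^2_{n,m}$ such that $\Theta^z_{n+1}$ is a homomorphism on $C^*(1,a)$ and $\Theta^z_{n+1}(a)\in D(z_{n+1})$. Both $\dim H_{n,2}$ and $\dim K_{n,2}$ are divisible by $2^{\beta_n}$. By (\ref{eD}), so is the rank of every projection in $D(z_{n+1})$. Hence (\ref{erk}), with $i=n+1$, gives
$$
\dist(c,2^{\beta_n}N_{n+1}^{-1}\Z)\le\dt_{n+1,2}+5\eta.
$$

Now let $\eta\to0$. For every $n\ge0$ we obtain an integer $r_n$ with
\begin{equation}\label{ern}
|c-r_n/N_n|\le\dt_{n,3},
\end{equation}
and a multiple $r_{n+1}'$ of $2^{\beta_n}$ with $|c-r'_{n+1}/N_{n+1}|\le\dt_{n+1,2}$. By (\ref{edt}), $|r_{n+1}-r'_{n+1}|\le1/2$. So $r_{n+1}=r'_{n+1}$, and $2^{\beta_n}$ divides $r_{n+1}$.

\emph{Step 3: the approximations are all equal.} By Step 2 and (\ref{ear}), the integer $r_{n+1}-\kappa_nr_n$ is divisible by $2^{\beta_n}$. On the other hand, (\ref{ern}), (\ref{ear}) and (\ref{edt}) give
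\begin{align*}
|r_{n+1}-\kappa_nr_n|&\le N_{n+1}(\dt_{n+1,3}+\dt_{n,3})\\
&=N_nj_{n,3}+2N_{n+1}\dt_{n+1,3}\\
&\le N_nj_{n,3}+1/2<2^{\beta_n}.
\end{align*}
So $r_{n+1}=\kappa_nr_n$ for all $n\ge0$. Since $N_0=1$, it follows that $r_n/N_n=r_0$ for all $n$. By (\ref{ern}), $c=r_0$. Thus $c$ is an integer in $[0,1]$.
\end{proof}

\begin{cor}\label{Cproj}
Let $A$ be as in \ref{Npar}.
\begin{enumerate}
\item The only projections in $\Au$ are $0$ and $1$.
\item For $k\ge2$ there is no unital homomorphism $M_k\to A^\omega$.
\item If a self-adjoint element $b\in A$ has the same spectral distribution with respect to every $\tau\in T(A)$, then $b$ is a scalar. In particular, no unitary in $A$ is a Haar unitary for all tracial states.
\end{enumerate}
\end{cor}

\begin{proof}
(1) A projection $q\in\Au$ lifts to a $\|\cdot\|_{2,u}$-Cauchy sequence $(a_l)$ of positive contractions in $A$ with $\|a_l-a_l^2\|_{2,u}\to0$. Then $\tau(a_l)\to\tau(q)$ and $\tau(a_l-a_l^2)\to0$ uniformly on $T(A)$. By \ref{Tproj}, either $\tau(q)=0$ for all $\tau$ or $\tau(1-q)=0$ for all $\tau$. So $q=0$ or $q=1$.

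(2) Suppose that there is such a homomorphism. Lift the image of a minimal projection of $M_k$ to a sequence $(a_l)$ of positive contractions. Every sequence $(\tau_l)$ in $T(A)$ induces a tracial state on $A^\omega$, so $\lim_\omega\tau_l(a_l)=1/k$. Hence
$$
\lim_\omega\sup_{\tau\in T(A)}|\tau(a_l)-1/k|=0.
$$
Also $\lim_\omega\|a_l-a_l^2\|_{2,u}=0$. Thus $f=1/k$ satisfies (\ref{ehyp}), which contradicts \ref{Tproj}.

(3) Let $\mu$ be the common distribution, and suppose that it is not a point mass. Then there is $\lambda\in\R$ with $\mu(\{\lambda\})=0$ and $0<c<1$, where $c=\mu((\lambda,\infty))$. Let $g:\R\to[0,1]$ be continuous and agree with the indicator function of $(\lambda,\infty)$ outside a neighborhood of $\lambda$ of measure less than $\eta$. Then $a=g(b)$ satisfies (\ref{ehyp}) with $f=c$. This contradicts \ref{Tproj}. So $\mu$ is a point mass. Since $A$ is simple, its tracial states are faithful, and $b$ is a scalar. For the last assertion, apply this to the real part of the unitary.
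\end{proof}

We end by collecting \ref{Lsimple}, \ref{Trfd}, \ref{Ccone}, \ref{Tmono} and \ref{Cproj} in one statement.

\begin{thm}\label{MT}
There are unital separable simple non-elementary AH-algebras $A$ with the following properties:
\begin{enumerate}
\item every finitely generated \SCA\ of $M_k(A)$ is residually finite dimensional, for every $k\ge1$;
\item $A\otimes\cK$ has no non-zero $\cZ$-stable \SCA, and in particular there is no non-zero homomorphism $\cW\to A\otimes\cK$.
\end{enumerate}
One such algebra has a unique tracial state. Another has a uniform tracial completion whose only projections are $0$ and $1$.
\end{thm}

\end{document}
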